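\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newenvironment{remark}[1][Remark]{\par\noindent\textsc{#1. }}{\par\medskip}
\renewcommand{\qedsymbol}{$\blacksquare$}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\s}{\underline{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Log}{\operatorname{Log}}

\begin{document}

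\title[Rays Landing at Periodic Points]{Rays landing at periodic points of
 entire functions \\ with unbounded singular orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 By a theorem of Douady, a periodic ray lands at each repelling or parabolic
 periodic point of a polynomial with connected Julia set. An analog is known
 for entire functions with bounded postsingular set. Benini and Rempe asked
 what happens when singular orbits are unbounded but do not escape, and noted
 that this is unknown even for cosine maps.

 We prove Douady's theorem for all cosine maps with nonescaping critical
 values. More generally, we prove it for a class of finite-order functions
 with arbitrarily many singular values, which contains all trigonometric
 polynomials and all maps $Pe^Q+c$ with nonescaping singular values. If
 critical values are allowed to escape, we show that periodic points are still
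 accessible along curves of escaping points.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a polynomial none of whose critical points escapes to $\infty$.
Douady proved that every repelling or parabolic periodic point of $p$ is the
landing point of a periodic dynamic ray \cite[Theorem 18.11]{milnor}; compare
\cite{eremenkolevin,hubbard}. This theorem is what allows the construction of
puzzles. When critical points escape, repelling periodic points can still be
reached from the basin of infinity \cite{eremenkolevin}, but not always along
a periodic ray \cite{levinprzytycki}.

For a transcendental entire function $f$, the basin of infinity is replaced by
the escaping set
\[ I(f):=\{z\in\C: f^n(z)\to\infty\}, \]
and the critical values by the set $S(f)$ of singular values. If $f$ has finite
order and $S(f)$ is bounded, then $I(f)$ consists of curves \cite{rrrs}, so one
can ask for an analog of Douady's theorem. This was obtained for several types
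of exponential maps by Schleicher and Zimmer \cite{sz}, for geometrically
finite functions by Mihaljevi\'c-Brandt \cite{mb}, and for postsingularly
bounded exponential maps by Benini and Lyubich \cite{bl}. Benini and Rempe
\cite{br} then treated all functions with bounded postsingular set.

However, an orbit of a transcendental function can be unbounded without
escaping. The singular orbits may even be dense in the plane, and then the
expansion on which these proofs rely is not available. Two general results
limit the number of exceptions in this situation. Using the structure of
parameter space, Rempe \cite{landing} showed that an exponential map with
nonescaping singular value has at most one exceptional periodic orbit. Benini
and Fagella \cite{bf} bounded the number of exceptional repelling orbits by the
number of singular values, assuming that all periodic rays land. (See also
\cite{pardo} for functions whose critical orbits escape and are well
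separated.) In the appendix of \cite{br}, Benini and Rempe ask whether their
theorem extends to unbounded nonescaping singular orbits, and they point out
that the accessibility of repelling periodic points is open already for cosine
maps. We settle this case completely.

\begin{thm}[Cosine Maps]\label{thm:cosine}
 Let $f(z)=ae^z+be^{-z}$, where $a,b\neq0$, and let $\alpha$ be a repelling or
 parabolic periodic point of $f$. Then $\alpha$ is connected to $\infty$ by a
 curve in $I(f)$. If neither critical value escapes, then $\alpha$ is the
 landing point of a periodic dynamic ray.
\end{thm}

The proof takes place in the dynamical plane and uses little about the
function. To state the general result, let us call a singular value
\emph{tame} if it is not an asymptotic value and the local degrees of $f$ at
its preimages are bounded, and \emph{wild} otherwise. We say that $f$ has
\emph{small injectivity radius} if there are $C_*>0$ and $\eps\in(0,1]$ such
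that, for every $z\in\C$,
\begin{equation}\label{eqn:small}
 \text{$f$ is not injective on the disk of radius $C_*(1+|z|)^{1-\eps}$
 around $z$.}
\end{equation}
For example, every periodic function has this property.

\begin{thm}[Landing at Periodic Points]\label{thm:main}
 Let $f$ be a transcendental entire function of finite order, with finitely
 many singular values and small injectivity radius. Suppose that at most one
 wild singular value has an unbounded orbit, and let $\alpha$ be a repelling or
 parabolic periodic point.
 \begin{enumerate}
  \item If no wild singular value escapes, then $\alpha$ is connected to
   $\infty$ by a curve in $I(f)$.
  \item If no singular value escapes, then $\alpha$ is the landing point of a
   periodic dynamic ray.
 \end{enumerate}
\end{thm}
\begin{remark}[Remark 1]
 The hypothesis in (a) cannot be omitted: the fixed point of $e^z$ with
 imaginary part in $(0,\pi)$ is not accessible from the escaping set; see the
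 appendix of \cite{br}.
\end{remark}
\begin{remark}[Remark 2]
 We neither assume nor prove the other half of the Douady--Hubbard landing
 theorem, namely that every periodic ray lands.
\end{remark}

\begin{cor}[Explicit Families]\label{cor:families}
 Let $P$ and $Q$ be polynomials, with $P\not\equiv0$ and $Q$ nonconstant, and
 let $L$ be a nonconstant Laurent polynomial. Suppose that
 \[ f(z)=L\bigl(e^{Q(z)}\bigr)\qquad\text{or}\qquad f(z)=P(z)e^{Q(z)}+c, \]
 and that no singular value of $f$ escapes. Then every repelling or parabolic
 periodic point of $f$ is the landing point of a periodic dynamic ray.
\end{cor}

Thus the bound of \cite{bf} can be replaced by zero in these families.
(Exponential maps belong to both of them, but our concern is with functions
that have several free singular values.)

Our construction near $\infty$ resembles that in Rempe's analog of B\"ottcher's theorem
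\cite[Section 4]{topescaping}. There, model curves are pulled back with uniform
control as long as they stay beyond a threshold, and this threshold depends on
the size of the singular value but not on its orbit. We pull back a straight
line in a similar manner, with a very large threshold $R$. Beyond the threshold,
a fundamental piece of each curve is covered by $O(\log R)$ disks. A second
theme of \cite{topescaping} is that the period $2\pi i$ imposes a fixed scale
on the dynamical plane; condition \eqref{eqn:small} takes over this role.

Below the threshold, we prove three estimates by a simultaneous induction.
First, as long as the pullbacks of our disks stay in $\{|z|<R/2\}$, a singular
orbit can interfere with them only when it first leaves this region, so the
pullbacks have bounded degree. Second, an area estimate shows that they
approach the orbit of $\alpha$ after $O((\log R)^3)$ steps. Third, by
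\eqref{eqn:small}, so few disks cannot reach further than a power of $\log R$,
which is much less than $R/2$.

Several of the tools are borrowed. The use of area in the quotient torus goes
back to the polynomial case \cite{eremenkolevin,hubbard}. We also use
distortion bounds for maps of bounded degree as in \cite{cjy}, Przytycki's
shrinking neighborhoods \cite{przytycki}, and a form of the head-start
condition of \cite{rrrs}. The idea of disregarding a singular orbit once it
has left the relevant region appears in \cite{bf}. The final passage from a
compact family of rays to a periodic one follows \cite{bl}.

\subsection*{Organization of the article}
Sections \ref{sec:infinity} and \ref{sec:orbit} describe the dynamics near
$\infty$ and near the periodic orbit. Section \ref{sec:disks} deals with the
pullbacks of a single disk, and Section \ref{sec:bounds} contains the
induction. The results above are deduced in Section \ref{sec:landing}, and
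Section \ref{sec:questions} lists some questions.

\subsection*{Remarks on notation}
As in \cite{br}, a \emph{periodic dynamic ray} is an injective curve
$g:\R\to I(f)$ with $g(t)\to\infty$ as $t\to+\infty$ and $f^q(g(t))=g(t+1)$ for
some $q\geq1$. It \emph{lands} at $\alpha$ if $g(t)\to\alpha$ as
$t\to-\infty$.

We write $\D_r(z)$ for the disk of radius $r$ around $z$, set $\D_r:=\D_r(0)$
and $\D:=\D_1$, and let $\HH$ be the right half plane. The hyperbolic density
and distance (of curvature $-1$) in a domain $V$ are $\rho_V$ and $\dist_V$. If
$V$ is simply connected, then
\begin{equation}\label{eqn:koebe}
 \rho_V(z)\geq \frac{1}{2\dist(z,\partial V)}.
\end{equation}

From now on, $f$ and $\alpha$ are as in Theorem \ref{thm:main}\,(a), and $\Orb$
is the orbit of $\alpha$. After conjugating by a dilation, we may assume that
$S(f)\cup\{f(0)\}\subset\D$. We fix $\beta\geq1$ such that
$\log|f(z)|\leq|z|^\beta$ for large $|z|$. The number $R$ is always assumed to
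be sufficiently large, and we set
\[ x:=\log R,\qquad N:=\lceil x^4\rceil,\qquad \omega(z):=(1+|z|)^\eps. \]
Positive constants $c,C,C_0,C_1,\dots$ may depend on $f$ and $\Orb$, but never
on $R$. Proofs end with $\blacksquare$, and a quoted result ends with
$\square$.

\section{Curves Near Infinity}\label{sec:infinity}

The components of $f^{-1}(\C\setminus\overline{\D})$ are the \emph{tracts} of
$f$; they are simply connected and do not contain $0$. A \emph{logarithmic
branch} is a conformal map $\phi$ from $\HH$ onto a tract with
$f\circ\phi=\exp$. The univalent function $\log\phi$ covers no disk of radius
greater than $\pi$. By Koebe's theorem, $|(\log\phi)'(u)|\leq4\pi/\re u$
(compare \cite[Lemma 1]{eremenkolyubich}), so
\begin{equation}\label{eqn:contraction}
 |\log\phi(u)-\log\phi(u')|\leq4\pi\dist_{\HH}(u,u').
\end{equation}
The following class of curves takes the place of the straight model rays of
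\cite{topescaping}. Set $K:=4\pi\beta+1$.

\begin{defn}[Steady Curves]
 Let $\gamma:[a,\infty)\to\{|z|\geq R^2\}$ be a curve tending to $\infty$, and
 let $u$ be a continuous logarithm of $\gamma$. We call $\gamma$ \emph{steady}
 if
 \[ |u(t)-u(t')|\leq K\re u(t')\qquad\text{whenever } a\leq t\leq t'. \]
 An interval $[\tau,\tau']$ is \emph{$\eta$-short} for $\gamma$ if
 $|u(t)-u(\tau)|\leq\eta\re u(\tau)$ for all $t\in[\tau,\tau']$. We call
 $\gamma$ \emph{$(\eta,M)$-divisible} if every interval $[a,a']$ with
 $\log|\gamma(a')|\leq R^{2\beta}$ can be cut into at most $Mx$ intervals which
 are $\eta$-short.
\end{defn}

\begin{lem}[Pullbacks of Steady Curves]\label{lem:steady}
 For every $\eta\in(0,1)$ there is $M$ such that the following holds for large
 $R$.
 \begin{enumerate}
  \item If $|z_0|=R^2$, then $t\mapsto z_0e^t$, $t\geq0$, is steady and
   $(\eta,M)$-divisible.
  \item Let $\gamma:[a,\infty)\to\C$ be steady, and let $\tilde\gamma$ be a
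   curve with $f\circ\tilde\gamma=\gamma$ and $|\tilde\gamma(a)|\leq R$. Let $b$
   be the last time at which $|\tilde\gamma|=R^2$. Then
   $\tilde\gamma|_{[b,\infty)}$ is steady and $(\eta,M)$-divisible, and
   $|\gamma|\geq2|\tilde\gamma|$ on $[b,\infty)$.
 \end{enumerate}
\end{lem}
\begin{proof}
 In (a), steadiness is clear, and we cut at the points where
 $\re u=2x(1+\eta)^j$.

 In (b), note that $\tilde\gamma$ tends to $\infty$ because $\gamma$ does. Write
 $\tilde\gamma=\phi\circ u$ with a logarithmic branch $\phi$, and set
 $\tilde u:=\log\phi\circ u$ and $y:=\log\re u$. Then $y\geq1$. Let
 $a\leq t\leq t'$. By steadiness,
 \begin{equation}\label{eqn:monotone}
  y(t)\leq y(t')+\log(K+1).
 \end{equation}
 Hence the hyperbolic distance $\Delta$ between $u(t)$ and $u(t')$ satisfies
 \[ e^\Delta\leq2\cosh\Delta=2+\frac{|u(t)-u(t')|^2}{\re u(t)\re u(t')}
    \leq(K+2)^2e^{y(t')-y(t)}. \]
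 By \eqref{eqn:contraction}, with $C_0:=8\pi\log(K+2)$,
 \begin{equation}\label{eqn:increment}
  |\tilde u(t)-\tilde u(t')|\leq4\pi\bigl(y(t')-y(t)\bigr)+C_0.
 \end{equation}
 On $[b,\infty)$, we have $\re\tilde u\geq2x$ and, by the choice of $\beta$,
 also $y\leq\beta\re\tilde u$. So if $t'\geq b$ and $2x\geq C_0$, then the
 right-hand side of \eqref{eqn:increment} is at most $K\re\tilde u(t')$. This
 proves steadiness.

 Taking $t=a$ in \eqref{eqn:increment} gives $\re\tilde u\leq x+4\pi y+C_0$. On
 $[b,\infty)$, it follows that $\re\tilde u\leq8\pi y+2C_0$. Since $y$ is large,
 this is less than $e^y-1$, and thus $|\gamma|\geq2|\tilde\gamma|$.

 Finally, let $\delta:=\eta/(8\pi\beta)$ and $y_j:=(1+\delta)^jy(b)$. Let
 $\tau_j$ be the first time in $[b,\infty)$ at which $y=y_j$. For
 $t\in[\tau_j,\tau_{j+1}]$, inequality \eqref{eqn:increment} yields
 \[ |\tilde u(t)-\tilde u(\tau_j)|\leq4\pi\delta y_j+C_0
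    \leq\Bigl(\frac\eta2+\frac{C_0}{2x}\Bigr)\re\tilde u(\tau_j). \]
 So these intervals are $\eta$-short for large $R$. If $\tau_j\leq a'$ and
 $\log|\tilde\gamma(a')|\leq R^{2\beta}$, then by \eqref{eqn:monotone},
 \[ (1+\delta)^j\leq y_j\leq\beta R^{2\beta}+\log(K+1). \]
 Hence the number of such $j$ is at most $Mx$, for a suitable $M$.
\end{proof}

\section{Dynamics Near the Periodic Orbit}\label{sec:orbit}

The next lemma lets us treat repelling and parabolic orbits together.

\begin{lem}[Height Function]\label{lem:height}
 There are a bounded open set $U\subset\C\setminus\Orb$ which meets the Julia
 set, a harmonic function $h:U\to(-\infty,0)$, a branch $\psi$ of $f^{-1}$ on
 $U$, and a bounded set $Z\supset\Orb$ with $f(Z)\subset Z$, such that
 \begin{enumerate}
  \item $\psi$ maps $U$ conformally onto $\{h<-1\}$, and $h\circ\psi=h-1$;
  \item $\dist(z,\Orb)\to0$ as $h(z)\to-\infty$, and $h(z)\to0$ as $z$ tends to
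   a point of $\partial U\setminus\Orb$;
  \item $|\nabla h(z)|\dist(z,Z)\leq C$ for all $z\in U$;
  \item the integral of $|\nabla h|^2$ over $\{-n-1\leq h<-n\}\setminus Z$ is at
   most $C$, for all $n\geq0$.
 \end{enumerate}
\end{lem}
\begin{proof}
 Suppose that $\Orb$ is repelling, with period $p$ and multiplier $\mu$. Let
 $\chi_j$ be Koenigs coordinates for $f^p$ at the points of $\Orb$. We set
 $h:=p\log|\chi_j|/\log|\mu|+c_j$ and $Z:=\Orb$.

 Suppose that $\Orb$ is parabolic. Choose a cycle of repelling petals, of length
 $p$, with Fatou coordinates $\chi_j$ mapping them onto left half planes and
 conjugating $f^p$ to $w\mapsto w+1$ \cite[\S10]{milnor}. We set
 $h:=p\re\chi_j+c_j$. There is $b>0$ such that the points with
 $|\im\chi_j|\geq b$ lie in attracting petals and their orbits remain close to
 $\Orb$. Let $Z$ consist of these orbits together with $\Orb$.

 In both cases, choose the constants $c_j$ so that $h\circ f=h+1$. Add a large
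 constant to $h$, and let $U:=\{h<0\}$. Then (a) and (b) are clear. In the
 coordinates $\chi_j$, the set in (d) is contained in $p$ round annuli of fixed
 modulus, or in $p$ rectangles of fixed size, which proves (d). Property (c) is
 immediate in the repelling case. In the parabolic case, it follows by applying
 Koebe's distortion theorem to $\chi_j^{-1}$ along a vertical segment of length
 at most $b$.
\end{proof}

A \emph{backward orbit} is a sequence $(z_n)_{n\geq0}$ with $f(z_{n+1})=z_n$.
Suppose that $z_n\in U$ and $z_{n+1}=\psi(z_n)$ for all large $n$. Then
$h(z_n)+n$ is eventually equal to a constant $H$, which we call the
\emph{height} of the backward orbit. By Lemma \ref{lem:height}\,(a) and downward
induction,
\begin{equation}\label{eqn:height}
 z_n\in U,\quad h(z_n)=H-n\quad\text{and}\quad z_{n+1}=\psi(z_n)
 \qquad\text{whenever } n>H.
\end{equation}

\begin{lem}[A First Backward Orbit]\label{lem:start}
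 Every point $z_0$ with $|z_0|=R^2$ has a backward orbit of height at most $3x$
 such that $|z_n|\leq Cx^{4\pi}$ for all $n\geq1$.
\end{lem}
\begin{proof}
 Fix a logarithmic branch $\phi$, and a disk $U'\Subset U$ which meets the Julia
 set. By \eqref{eqn:contraction}, $|\phi(\Log z)|\leq C(\log|z|)^{4\pi}$ for
 $|z|\geq e$. Fix $r\geq e$ so large that this bound is less than $|z|/e$ for
 $|z|\geq r$. By Montel's theorem, we may also assume that $\bigcup_jf^j(U')$
 contains $\{|z|\geq r\}$. By compactness, the set
 $X:=f(\overline{\D_r})\setminus\D_r$ is covered by the sets $f^j(U')$ with
 $j\leq n_0$, for some $n_0$.

 Define $z_{n+1}:=\phi(\Log z_n)$ as long as this point has modulus at least
 $r$. The process stops at some $n\leq2x$, and then $z_n\in X$. From there,
 continue backwards into $U'$ in at most $n_0$ steps, and afterwards apply
 $\psi$. The height is at most $2x+n_0$, and the points after $z_n$ lie in a
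 fixed bounded set.
\end{proof}

\section{Pullbacks of Disks}\label{sec:disks}

We begin with two facts about proper maps. The second is the only place where
\eqref{eqn:small} is used.

\begin{lem}[Maps of Bounded Degree]\label{lem:proper}
 Let $V,V'\subsetneq\C$ be simply connected domains.
 \begin{enumerate}
  \item Let $G:V\to\D$ be holomorphic and proper, of degree at most $d$, and let
   $0<\theta<1$. Then every connected subset of $G^{-1}(\D_\theta)$ has
   hyperbolic diameter at most $4d\operatorname{artanh}(\theta^{1/d})$ in $V$.
  \item If $f:V\to V'$ is proper, of degree at most $d$, then
   $|\omega(z)-\omega(z')|\leq C_d\dist_V(z,z')$ for all $z,z'\in V$. Here $C_d$
   depends only on $f$ and $d$.
 \end{enumerate}
\end{lem}
\begin{proof}
 In (a), we may assume that $V=\D$, so that $G$ is a Blaschke product. Where
 $|G|<\theta$, one of its factors has modulus less than $\theta^{1/d}$. So
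 $G^{-1}(\D_\theta)$ is covered by at most $d$ hyperbolic disks of radius
 $2\operatorname{artanh}(\theta^{1/d})$.

 For (b), let $z\in V$ and $\delta:=1/\rho_V(z)$. Riemann maps centered at $z$
 and $f(z)$ turn $f$ into a Blaschke product $B$ of degree at most $d$ with
 $B(0)=0$. Every sequence of such products has a subsequence which converges
 locally uniformly to a nonconstant function. Hence $B$ is injective on some
 disk in $\D_{1/2}$ whose radius depends only on $d$. By Koebe's theorem, $f$ is
 injective on a disk $\D_{c_d\delta}(z')$ with $|z'-z|\leq4\delta$. Now
 \eqref{eqn:small} gives $c_d\delta<C_*(1+|z|+4\delta)^{1-\eps}$, and thus
 $\delta\leq C_d(1+|z|)^{1-\eps}$. So $|\nabla\omega|\leq C_d\rho_V$.
\end{proof}

We call $i\geq1$ an \emph{exit time} of a singular value $v$ if
\[ |f^i(v)|>R\qquad\text{and}\qquad|f^j(v)|<R/2\quad\text{for }0\leq j\leq i-2. \]
If $n$ is the first index with $|f^n(v)|\geq R/2$, then only $n$ and $n+1$ can
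be exit times. We say that $R$ is \emph{admissible} if no wild singular value
has an exit time.

\begin{lem}[Admissible Radii]\label{lem:admissible}
 There are arbitrarily large admissible values of $R$.
\end{lem}
\begin{proof}
 A singular value with bounded orbit has no exit time when $R$ is large. So
 suppose that $v$ is the wild singular value with unbounded orbit. Call $q$ a
 record if $|f^q(v)|>|f^j(v)|$ for all $j<q$. There are infinitely many records.
 Since $v$ does not escape, there are infinitely many records $q$ such that
 $q+1$ is not a record. For these, $v$ has no exit time with respect to
 $R:=2|f^q(v)|$.
\end{proof}

\begin{prop}[Pullbacks of Short Arcs]\label{prop:disks}
 There is $\eta\in(0,1)$ such that the following holds for all large admissible
 $R$. Let $\gamma_0,\gamma_1,\dots$ be curves on $I=[\tau,\tau']$ with
 $f\circ\gamma_{i+1}=\gamma_i$, where $|\gamma_0|\geq R^2$ and $I$ is
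 $\eta$-short for $\gamma_0$. Suppose that the backward orbit
 $z_i:=\gamma_i(\tau)$ has height at most $N/2$, and that $|z_i|\leq\sqrt R$ for
 $i\geq2$. Then there are domains $V_i\supset\gamma_i(I)$, $i\geq1$, with
 $f(V_{i+1})=V_i$, such that
 \begin{enumerate}
  \item $f(V_1)\subset\{|z|>R\}$, and $V_i\subset\D_{R/2}$ for $i\geq2$;
  \item $\omega$ varies by at most $C$ on $V_i$, for $i\geq2$;
  \item $V_i\subset U$ and $V_{i+1}=\psi(V_i)$ for $i\geq N$, and $h$ varies by
   at most $C$ on $V_N$;
  \item $\displaystyle|h(\gamma_N(\tau'))-h(\gamma_N(\tau))|^2
         \leq C\int_{V_N}|\nabla h|^2$.
 \end{enumerate}
\end{prop}
\begin{proof}
 Let $u$ be a logarithm of $\gamma_0$, and write $\gamma_1=\phi\circ u$ with a
 logarithmic branch $\phi$. For $0<r\leq1/2$, let $V_1(r)$ be the image under
 $\phi$ of the disk of radius $r\re u(\tau)$ around $u(\tau)$. Let $V_{i+1}(r)$
 be the component of $f^{-1}(V_i(r))$ which contains $z_{i+1}$. Since
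 $\re u(\tau)\geq2x$, we have $f^i(V_i(r))\subset\{|z|>R\}$. In particular, all
 these domains are disjoint from $Z$.

 Let $\nu:=\#S(f)$, let $d_0\geq1$ bound the local degrees of $f$ over the tame
 singular values, and set $d:=d_0^{2\nu}$. By \eqref{eqn:koebe}, a simply
 connected domain which omits $\alpha$ has hyperbolic density at least
 $1/(2|z-\alpha|)$. So two different singular values in such a domain have
 hyperbolic distance at least some $c>0$. Fix $\theta\leq1/2$ with
 $4d\operatorname{artanh}(\theta^{1/d})<c$.

 We construct radii $1/2=r_1>r_2>\dots>r_N$ such that
 \begin{equation}\label{eqn:degree}
  \text{$V_i(r_i)$ is simply connected, and $f^{i-1}:V_i(r_i)\to V_1(r_i)$ is
  proper of degree $\leq d$.}
 \end{equation}
 This holds for $i=1$, and it persists when $r_i$ is replaced by a smaller
 radius. Suppose that it holds up to level $i$, and set $r_i':=(1-1/N)r_i$. By
 Lemma \ref{lem:proper}\,(a), $V_i(r_i')$ has hyperbolic diameter at most
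 $C\log N$ in $V_i(r_i)$. If $i\geq2$, then Lemma \ref{lem:proper}\,(b) shows
 that $\omega\leq\omega(z_i)+C\log N$ on $V_i(r_i')$. Since
 $|z_i|\leq\sqrt R$, it follows that
 \begin{equation}\label{eqn:inside}
  V_i(r_i')\subset\D_{R/2}\qquad(i\geq2).
 \end{equation}

 If $V_i(r_i')$ contains no singular value, set $r_{i+1}:=r_i'$. Then $f$ maps
 $V_{i+1}(r_{i+1})$ conformally onto $V_i(r_{i+1})$.

 Otherwise, we call the level $i$ exceptional. Let $v\in V_i(r_i')$ be any
 singular value. Then $f^{i-j}(v)\in V_j(r_j')$ for $1\leq j\leq i$. By
 \eqref{eqn:inside}, $i$ is an exit time of $v$. Hence $v$ is tame, and there
 are at most $2\nu$ exceptional levels altogether. Set $r_{i+1}:=\theta r_i$. By
 the choice of $\theta$, the domain $V_i(r_{i+1})$ contains at most one singular
 value. As this value is tame, $V_{i+1}(r_{i+1})$ is simply connected and is
 mapped properly by $f$, with degree at most $d_0$. In both cases,
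 \eqref{eqn:degree} holds at level $i+1$.

 We have $r_N\geq\frac12(1-1/N)^N\theta^{2\nu}\geq4\eta$, where
 $\eta:=\theta^{2\nu}/32$. For $i\leq N$, let $V_i:=V_i(2\eta)$. By Lemma
 \ref{lem:proper}\,(a), $\gamma_i(I)$ has bounded hyperbolic diameter in $V_i$,
 and $V_i$ has bounded hyperbolic diameter in $V_i(4\eta)$. Together with
 \eqref{eqn:inside} and Lemma \ref{lem:proper}\,(b), this proves (a) and (b) for
 $i\leq N$.

 The domain $V':=V_N(4\eta)$ is simply connected and disjoint from $Z$. By
 \eqref{eqn:koebe} and Lemma \ref{lem:height}\,(c), $|\nabla h|\leq C\rho_{V'}$
 on $V'\cap U$. Also, $z_N\in U$ and $h(z_N)\leq-N/2$ by \eqref{eqn:height}. So,
 by Lemma \ref{lem:height}\,(b), a path of bounded hyperbolic length in $V'$
 starting at $z_N$ cannot leave $U$, and $h$ varies along it by at most $C$.
 Thus $V_N\subset U$, and we set $V_i:=\psi^{i-N}(V_N)$ for $i>N$. These domains
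 contain $\gamma_i(I)$, by \eqref{eqn:height} and uniqueness of lifts. This
 proves (c), and also (a) and (b) for $i>N$ because $U$ is bounded.

 Finally, transfer $h|_{V_N}$ to $\D$ by a Riemann map centered at $z_N$. Then
 $\gamma_N(I)$ lies in a fixed compact subdisk. On this subdisk, the squared
 gradient of a harmonic function is bounded by a constant times its Dirichlet
 integral over $\D$. This proves (d).
\end{proof}

\section{A Priori Bounds}\label{sec:bounds}

We now pull back a straight line towards $\Orb$, and show that the estimates of
the previous section never break down.

\begin{prop}[Uniform Control of Pullbacks]\label{prop:bounds}
 Let $R$ be large and admissible. Then there are curves
 $\gamma_n:[0,\infty)\to\C$ with $f\circ\gamma_{n+1}=\gamma_n$, and times
 $0=t_0<t_1<\dots$, such that for all $k\geq0$:
 \begin{enumerate}
  \item $|\gamma_k|\geq R^2$ on $[t_k,\infty)$, and if $k\geq1$, then
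   $|\gamma_{k-1}|\geq2|\gamma_k|$ there;
  \item $|\gamma_{k+1}(t_k)|\leq R$;
  \item if $t\in[t_k,t_{k+1}]$ and $i\geq N$, then $\gamma_{k+i}(t)\in U$ and
   $h(\gamma_{k+i}(t))\leq N-i$.
 \end{enumerate}
\end{prop}
\begin{proof}
 Take $\eta$ from Proposition \ref{prop:disks} and $M$ from Lemma
 \ref{lem:steady}. Choose $z_0$ with $|z_0|=R^2$ such that $\gamma_0(t):=z_0e^t$
 avoids the countably many points on the orbits of singular values. Let $(z_n)$
 be the backward orbit from Lemma \ref{lem:start}, and let $\gamma_n$ be the
 lift of $\gamma_0$ under $f^n$ which starts at $z_n$. We write $H(t)$ for the
 height of the backward orbit $(\gamma_n(t))_{n\geq0}$, when it is defined.

 We shall choose the $t_j$ inductively, and cut each $[t_j,t_{j+1}]$ into at
 most $Mx$ intervals that are $\eta$-short for $\gamma_j$. These are the
 intervals of \emph{generation} $j$. Such an interval $I$ is \emph{controlled}
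 if the conclusion of Proposition \ref{prop:disks} holds for the curves
 $(\gamma_{j+i}|_I)_{i\geq0}$; we denote the corresponding domains by $V_i(I)$.
 In this case,
 \begin{equation}\label{eqn:H}
  H(t)=h(\gamma_{j+N}(t))+j+N\qquad(t\in I).
 \end{equation}

 \medskip\noindent\textsc{Claim.} \emph{Let $t$ be either $t_k$ or an endpoint
 of an interval of generation $k$. Suppose that all intervals to the left of $t$
 are controlled. Then
 \begin{enumerate}
  \item[(i)] $H(t)\leq k+Cx^3$;
  \item[(ii)] $|\gamma_n(t)|\leq\sqrt R$ for all $n\geq k+2$, and also for
   $n=k+1$ if $t=t_k$.
 \end{enumerate}}
 \medskip

 By \eqref{eqn:H} and Proposition \ref{prop:disks}\,(c), $H$ varies by at most
 $C_1x$ on the controlled part of each $[t_j,t_{j+1}]$. So for (i), it suffices
 to bound $a_k$, where $a_j:=H(t_j)-j$. We have $a_0\leq3x$ and
 $|a_{j+1}-a_j|\leq C_1x+1$ for $j<k$.

 Let $C_2$ be a constant to be fixed in a moment, and set $b_l:=3x+lC_2x$.
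 Suppose that $a_k>b_m$ for some $m\geq1$. For each $l\in\{1,\dots,m\}$, there
 is $j<k$ with $a_j\leq b_l<a_{j+1}$. Then $H(t_{j+1})-H(t_j)>1$, so $H$
 increases by more than $1/(Mx)$ across some interval $I_l$ of generation $j$.
 Set $W_l:=V_N(I_l)$. By \eqref{eqn:H} and Proposition \ref{prop:disks}\,(d),
 \begin{equation}\label{eqn:area}
  \int_{W_l}|\nabla h|^2\geq\frac{c}{x^2}.
 \end{equation}
 On $W_l$, we have $|h-(b_l-N)|\leq C_3x$, where $C_3$ does not depend on $C_2$.
 We fix $C_2>2C_3$, so that the sets $W_l$ are pairwise disjoint.

 In fact, all the sets $\psi^{2n}(W_l)=V_{N+2n}(I_l)$, with $n\geq0$ and
 $1\leq l\leq m$, are pairwise disjoint. For equal $n$, this holds because
 $\psi$ is injective. If $n'>n$, then by Proposition \ref{prop:disks}\,(a),
 $f^{N+2n}$ maps $V_{N+2n}(I_l)$ into $\{|z|>R\}$, but maps $V_{N+2n'}(I_{l'})$
 onto $V_{2(n'-n)}(I_{l'})\subset\D_{R/2}$. These sets are also disjoint from
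 $Z$.

 Cut $W_1\cup\dots\cup W_m$ into finitely many slices along the level lines
 $h\in2\Z$. Move each slice by an even power of $\psi$ into one band
 $\{-2n_0-2\leq h<-2n_0\}$, where $n_0$ is large. The images are disjoint, and
 $\psi$ preserves the Dirichlet integral of $h$. By \eqref{eqn:area} and Lemma
 \ref{lem:height}\,(d), $m\leq Cx^2$. Hence $a_k\leq Cx^3$, which proves (i).

 For (ii), let $k':=\max(0,k-N)$, and follow $\gamma_n$ from time $t_{k'}$ to
 time $t$. We pass through at most $(N+1)Mx$ intervals. Each of them has
 generation at most $n-2$, so $\omega\circ\gamma_n$ varies on it by at most $C$,
 by Proposition \ref{prop:disks}\,(b). If $k'=0$, then the starting point is
 $z_n$, and $|z_n|\leq Cx^{4\pi}$. If $k'>0$, then $n-k'\geq N$, and the
 starting point lies in $U$ by Proposition \ref{prop:disks}\,(c). Thus
 \[ (1+|\gamma_n(t)|)^\eps\leq Cx^{4\pi}+Cx^5<e^{\eps x/2} \]
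 for large $R$. This completes the proof of the claim.

 \medskip
 Now suppose that $t_0,\dots,t_k$ have been chosen, that
 $\gamma_k|_{[t_k,\infty)}$ is steady and $(\eta,M)$-divisible, and that all
 intervals of generation less than $k$ are controlled. For $k=0$, this holds by
 Lemma \ref{lem:steady}\,(a). By (ii), $|\gamma_{k+1}(t_k)|\leq R$. Let
 $t_{k+1}$ be the last time at which $|\gamma_{k+1}|=R^2$. By Lemma
 \ref{lem:steady}\,(b), $\gamma_{k+1}|_{[t_{k+1},\infty)}$ is steady and
 $(\eta,M)$-divisible, and satisfies (a). Since
 $\log|\gamma_k(t_{k+1})|\leq R^{2\beta}$, we can cut $[t_k,t_{k+1}]$ as
 required.

 Consider the intervals of generation $k$ from left to right. If $\tau$ is the
 left endpoint of one of them, then the backward orbit
 $(\gamma_{k+i}(\tau))_{i\geq0}$ has height $H(\tau)-k\leq Cx^3\leq N/2$, by
 (i). Together with (ii), this verifies the hypotheses of Proposition
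 \ref{prop:disks}. So the interval is controlled, and the induction continues.
 Finally, $H<k+N$ on $[t_k,t_{k+1}]$, and (c) follows from \eqref{eqn:height}.
\end{proof}

\section{Landing of Rays}\label{sec:landing}

Let us recall the combinatorics of escaping points; see \cite[Section 2]{br}.
There is an arc $\delta$ which connects $\partial\D$ to $\infty$ outside of $\D$
and avoids the tracts. The components of the preimage of
$\C\setminus(\overline\D\cup\delta)$ are called \emph{fundamental domains}, and
only finitely many of them meet any given compact set. An \emph{address} is a
sequence $\s=s_0s_1\dots$ of fundamental domains, and $\sigma$ denotes the shift
on addresses. We set
\[ J_{\s}:=\{z\in\C: f^n(z)\in s_n\text{ and }|f^n(z)|\geq R
   \text{ for all }n\geq0\}. \]
The following holds for every function of finite order with bounded singular
set.

\begin{thm}[Arcs of Given Address
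 {\cite[Propositions 4.4 and 5.4, Theorem 5.6]{rrrs}}]\label{thm:arcs}
 Let $R$ be large and let $\s$ be an address. Then every closed, connected and
 unbounded subset of $J_{\s}$ is an arc from a finite point to $\infty$. Of any
 two such arcs, one contains the other. \hfill$\square$
\end{thm}

Fix a large admissible $R$, and let $\gamma_n$ and $t_k$ be as in Proposition
\ref{prop:bounds}. For $n\geq2$, the curve $\gamma_{n-1}([t_{n-1},\infty))$ lies
in a tract and outside $\overline\D$. So $\gamma_n([t_{n-1},\infty))$ lies in a
fundamental domain $F_n$. By Proposition \ref{prop:bounds}\,(b), only finitely
many different domains occur.

Let $\A$ be the set of addresses $\s$ for which there is a sequence
$n_j\to\infty$ such that, for each $m$, we have $F_{n_j-m}=s_m$ for all large
$j$. Then $\A$ is nonempty and compact, and $\sigma(\A)\subset\A$.

Given $\s\in\A$ and such a sequence, consider the pieces
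\[ P_i^j:=\gamma_{n_j}\bigl([t_{n_j-i},t_{n_j-i+1}]\bigr)
   \qquad(i\in\Z,\ i\leq n_j). \]
By Proposition \ref{prop:bounds}\,(c), they lie in $U$ for $i\geq N$, and in
$f^{N-i}(U)$ for $i<N$. Passing to a subsequence, we may assume that $P_i^j$
converges in the Hausdorff metric to a continuum $P_i$, for every $i$.
Consecutive sets $P_i$ intersect. We write
\[ \Lambda_m:=\bigcup_{i\leq m}P_i\qquad\text{and}\qquad
   \Lambda:=\bigcup_{i\in\Z}P_i, \]
and call $\Lambda$ a \emph{limit curve} at address $\s$.

\begin{lem}[Limit Curves]\label{lem:limits}
 Every limit curve $\Lambda$ is contained in $I(f)$. The sets $P_i$ tend to
 $\infty$ as $i\to-\infty$, and to a point of $\Orb$ as $i\to+\infty$. For large
 $i$, they lie in $\{h<-1\}$. For every $m\geq0$, the set $f^m(\Lambda_m)$ is an
 arc to $\infty$ in $J_{\sigma^m(\s)}$.
\end{lem}
\begin{proof}
 Let $m\geq\max(i,0)$. By Proposition \ref{prop:bounds}\,(a), we have
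 $|z|\geq2^{m-i}R^2$ on $f^m(P_i^j)$ for large $j$, and this set lies in $s_m$.
 So $f^m(P_i)$ satisfies the same bound and lies in the closure of $s_m$. Since
 $f^{m+1}(P_i)$ lies in the tracts and outside $\overline\D$, it follows that
 $f^m(P_i)\subset s_m$.

 Hence $\Lambda\subset I(f)$, and $f^m(\Lambda_m)$ is a closed, connected and
 unbounded subset of $J_{\sigma^m(\s)}$. By Theorem \ref{thm:arcs}, it is an
 arc. The statements about large $i$ follow from Proposition
 \ref{prop:bounds}\,(c) and Lemma \ref{lem:height}\,(b), since
 $\bigcup_{i>m}P_i$ is connected and disjoint from $\Orb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 Each $P_i$ is a continuum in the preimage of an arc under an iterate of $f$.
 Such a preimage is a locally finite graph, so $P_i$ is path-connected.
 Concatenating paths in the $P_i$, we obtain a curve in $I(f)$ which connects
 $\infty$ to a point of $\Orb$. One of its forward images connects $\infty$ to
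 $\alpha$. This proves (a).

 Now suppose that no singular value escapes. Then the arc $f^m(\Lambda_m)$
 contains no singular value of $f^m$. So each component of its preimage is
 mapped onto it homeomorphically, and $\Lambda_m$ is one of these components.
 Thus $\Lambda$ is an increasing union of arcs to $\infty$. By Lemma
 \ref{lem:limits}, it is an injective curve which lands at a point of $\Orb$,
 and $f$ is injective on it.

 We claim that $\Lambda$ depends only on $\s$. Let $\Lambda'$ be another limit
 curve at this address. By Theorem \ref{thm:arcs}, $\Lambda_0$ and $\Lambda_0'$
 agree near $\infty$, and the arcs $f^m(\Lambda_m)$ and $f^m(\Lambda_m')$ are
 nested for every $m$. By uniqueness of lifts, $\Lambda_m$ and $\Lambda_m'$ are
 nested. Hence one of $\Lambda$ and $\Lambda'$ contains the other. The inclusion
 cannot be strict, as the shorter curve would then land at an escaping point.

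 We may therefore write $g_{\s}:=\Lambda$. Replacing $n_j$ by $n_j-1$, we see
 that $f$ maps $g_{\s}$ bijectively onto $g_{\sigma(\s)}$. Near its landing
 point, $g_{\s}$ lies in $\{h<-1\}$, where $\psi\circ f$ is the identity. So
 $g_{\s}$ is the unique lift of $g_{\sigma(\s)}$ which is given by $\psi$ near
 the landing point. Since $g_{\s}$ tends to $\infty$ in $s_0$, the entry $s_0$
 is determined by $\sigma(\s)$. In other words, $\sigma:\A\to\A$ is injective.

 By compactness, there is $m$ such that $s_0$ is determined by $s_1\dots s_m$
 for all $\s\in\A$. Every initial word of an element of $\A$ is then determined
 by its length and its last $m$ entries. So $\A$ is finite, and $\sigma$
 permutes it. Choose $\s\in\A$ and $q\geq1$ with $\sigma^q(\s)=\s$. Then $f^q$
 maps the curve $g_{\s}$ homeomorphically to itself, moving all points towards
 $\infty$. Suitably parametrized, $g_{\s}$ is a periodic dynamic ray, and one of
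 its forward images lands at $\alpha$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cosine} and Corollary \ref{cor:families}]
 The functions in question have finite order, finitely many singular values and
 bounded local degrees. The only asymptotic value of $Pe^Q+c$ is $c$. An
 asymptotic value of $L\circ e^Q$ must be $L(0)$ or $L(\infty)$, and at most one
 of these is finite. So there is at most one wild singular value, and for cosine
 maps there is none.

 To check \eqref{eqn:small}, write $f$ locally as a function of $e^G$, where
 $G=Q$ or $G=Q+\log P$. Fix $r>0$. For large $|z|$, the map $G$ is univalent on
 $\D_r(z)$, and $|G'(z)|$ is bounded below by a constant which does not depend
 on $r$. If $r$ was chosen large enough, then by Koebe's theorem $G(\D_r(z))$
 contains two points that differ by $2\pi i$. So \eqref{eqn:small} holds with
 $\eps=1$, and Theorem \ref{thm:main} applies.
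\end{proof}

\section{Further Questions}\label{sec:questions}

The restriction on wild singular values was needed only in Lemma
\ref{lem:admissible}. So it may be replaced by the existence of arbitrarily
large admissible radii; we make no claim when these do not exist.

Finite order gave us $O(\log R)$ short arcs in each generation, and condition
\eqref{eqn:small} prevented these arcs from reaching the threshold $R$. We do
not know whether either assumption is necessary. For infinite order, rays would
have to be replaced by the filaments of \cite{br}.

\begin{question}[Functions Without Wild Singular Values]
 Suppose that $f$ has finitely many singular values, all of them tame and
 nonescaping. Is every repelling periodic point accessible from $I(f)$?
\end{question}

When the postsingular set is bounded, every point of a hyperbolic set is
accessible \cite{bl,br}. Our area estimate uses the quotient of $U$ by $\psi$,
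which has no direct counterpart for a nonperiodic point.

\begin{question}[Hyperbolic Sets]
 Under the hypotheses of Theorem \ref{thm:main}\,(b), is every point of a
 hyperbolic set the landing point of a dynamic ray?
\end{question}

\end{document}
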